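\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Exact limit shapes for the Abelian Sandpile Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Abelian sandpile growth model $n$ chips are added at the origin of $\Z^2$ to a constant background of height $h\le 2$. The scaling limit solves a nonlinear free boundary problem defined by an Apollonian circle packing. We show that this problem becomes linear when the position is regarded as a function of the Hessian.

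For $h=1$ and $h=2$ we solve the linear problem by a contour integral and obtain the whole fractal limit. For $h=2$ the toppled square has area $(1+\lambda+o(1))n$, where $\lambda$ is the real root of $\lambda^3-\lambda^2+6\lambda-8$. For $h=1$ the limit shape is an explicit convex polygon with infinitely many sides. In both cases the limiting density is piecewise constant.

For $h\le 0$, which includes the classical sandpile, we obtain the limit from a sequence of finite linear systems, and we prove that the limiting density is not piecewise constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Abelian Sandpile Model} (ASM) of Bak, Tang and Wiesenfeld \cite{BTW} moves chips on $\Z^2$ by a single rule: a site holding four or more chips \emph{topples}, passing one chip to each neighbor. Fix an integer $h\le 2$, the \emph{background height}. Put $h$ chips at every site, add $n$ chips at the origin, and topple until the configuration is stable. The \emph{odometer} $u_n(x)$ counts the topplings at $x$, and $D_{n,h}=\{u_n>0\}$ is the set of toppled sites.

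Pegden and Smart \cite{PS} proved that $n^{-1}u_n(\sqrt n\,x)$ converges to a function $u$, and that the rescaled stable configuration converges weakly to the density $s_\infty=h+\Delta u$ (see \cite{Bou} for $h\ne0$). The support $K_h$ of $u$ is the \emph{limit shape}. Levine, Pegden and Smart \cite{LPS16,LPS17} expressed the equation satisfied by $u$ in terms of an Apollonian circle packing. They also constructed local fractal solutions, and left the global geometry of $s_\infty$ as an open problem. An explicit solution is known for a Dirichlet problem on the square \cite{PS20}, and one has been announced for the sandpile identity \cite{Spo}. The single-source problem has not been solved for any $h$.

The known results on $K_h$ are bounds and qualitative statements. Inner and outer bounds are proved in \cite{LP,FLP}, and $K_0$ has a Lipschitz boundary \cite{AS}. For $h=2$ the toppled set is a square \cite{FR}, whose size was not known. It was asked in \cite[Question 6.2]{HLMPPW} whether $K_h$ is a regular $(12-4h)$-gon. Recently Shmalo \cite{Shm} ruled this out for $h\le1$, and Kalinin \cite{Kal} showed that the boundary contains four segments. Exact limit shapes were computed by Alevy and Mkrtchyan \cite{AM} for a dissipative deformation, the Leaky-ASM, but their method does not reach the ASM.

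In this paper we linearize the equation for $u$, and solve it in closed form for $h=1$ and $h=2$. Throughout, $\lambda=1.26329\ldots$ is the real root of
\begin{equation}\label{eq:cubic}
\lambda^3-\lambda^2+6\lambda-8=0 .
\end{equation}
Our first main result gives the two limit shapes.

\begin{thm}\label{thm:shape}
For $h\in\{1,2\}$ the sets $n^{-1/2}D_{n,h}$ converge to $K_h$ in the Hausdorff distance.
\begin{enumerate}
\item $K_2$ is the square of side $\sqrt{1+\lambda}=1.50442\ldots$ centered at the origin with sides parallel to the axes.
\item $K_1$ has the symmetries of the square, and in the sector $0\le x_2\le x_1$ it is given by
\begin{equation}\label{eq:K1}
kx_1+x_2\le (k+\sqrt2-1)\rho-\gamma\,(1-\mu^{k-1}),\qquad k=1,2,3,\dots,
\end{equation}
where
\begin{align*}
\mu&=\frac{\lambda+1-\sqrt2}{\lambda+1+\sqrt2}=0.23088\ldots,\\
\rho&=\frac{\sqrt{\lambda+1}}{8}\left(1+\frac1{\sqrt2}+\frac1{2(\lambda+1)}+\frac{\sqrt2}{\lambda+\sqrt2}\right)=0.46189\ldots,\\
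\gamma&=\frac{(3-\lambda)\sqrt{\lambda+1}}{32\sqrt2}\left(2-\sqrt2+\frac{5\sqrt2-7}{\lambda+1}\right)=0.03563\ldots.
\end{align*}
\end{enumerate}
\end{thm}

\begin{remark}
For $h=2$ the half-side is asymptotic to $0.7522\ldots\sqrt n$. This agrees with the value $0.75\sqrt n$ from simulations reported in \cite{FLP}. Every inequality in \eqref{eq:K1} defines a side of $K_1$. The eight longest sides lie on a regular octagon, and $K_1$ omits less than half a percent of the area of that octagon. This explains why simulations show an octagon with slightly rounded corners.
\end{remark}

We also determine the fractal inside the limit shape. Identify $\R^2$ with $\C$. Every real symmetric $2\times2$ matrix can be written as
\[
M(w,r):z\mapsto rz+w\bar z,\qquad w\in\C,\ r\in\R,
\]
and has eigenvalues $r\pm|w|$. We use two planes: the $z$-plane of positions and the $w$-plane of Hessians. Set
\[
R=1-h/2,\qquad O=\{w:|w|\le R\}.
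\]
The \emph{large discs} are the discs of radius $\frac12$ centered at the points of $R+\frac12+\Z[i]$. Starting from the large discs and the lines $\Re w\in R+\Z$, repeatedly inscribe a disc in every triangular gap. Let $\mathcal B$ be the resulting Apollonian packing and $\Lambda$ the complement of its open discs. We write $w_C$ and $r_C$ for the center and radius of a disc $C$.

Let $\Sigma$ be the Riemann surface of $\sqrt w$. The eight symmetries of the square act on $\Sigma$ through the coordinate $\sqrt w$. A map from objects on $\Sigma$ to $\C$ is \emph{symmetric} if it commutes with these symmetries. Thus the reflections in the rays $\arg w=0$ and $\arg w=\pi/2$ correspond to $z\mapsto\bar z$ and $z\mapsto i\bar z$.

\begin{thm}\label{thm:patches}
Let $h\in\{1,2\}$. To each lift to $\Sigma$ of each disc $C\ne O$ of $\mathcal B$ corresponds an open set $P_C$, possibly empty, on which
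\[
D^2u=M(w_C,R+r_C)\qquad\text{and}\qquad s_\infty=2+2r_C .
\]
These sets are disjoint and fill $K_h$ up to a null set. For a large disc we have $\nabla u(z)=M(w_C,R+\frac12)z-y_C$ on $P_C$, where $y_C$ is the contour integral \eqref{eq:y}. All the sets $P_C$ are obtained from the numbers $y_C$ by iterating the three linear substitution rules of Lemma \ref{lem:rules}.
\end{thm}

For $h\le0$ the circle $\partial O$ cuts through discs of $\mathcal B$, and we do not obtain a closed formula. The problem is still linear, in the following sense. Let $\eps$ be small and $N=1/\eps$. An \emph{$\eps$-sample} is a finite set $S=S'\cup S''$, invariant under reflection in both axes, where
\[
S'\subset\Lambda\cap\{R<|w|\le N-\eps\},\qquad S''\subset\{|w|=N\},
\]
and every point of each set on the right is at distance less than $\eps$ from the corresponding set on the left. Form the Voronoi diagram whose sites are the points of $S$ and the disc $O$, and lift it to $\Sigma$. Take one unknown $z_f\in\C$ for each Voronoi edge $f$. Whenever two edges $f,f'$ of the region of a site $p$ meet at a Voronoi vertex $w$, impose the real linear equation
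\begin{equation}\label{eq:system}
z_f-z_{f'}\in\R\sqrt{p-w}.
\end{equation}
Here $p=0$ for the site $O$. For the two unbounded edges of an unbounded region we impose $z_f-z_{f'}\in\R\sqrt{-p}$.

\begin{thm}\label{thm:linear}
Let $h\le1$. For every $\eps$-sample with $\eps$ small, the symmetric solutions of \eqref{eq:system} form a real line. For a nonzero solution, the points $z_f$ attached to the region of $O$ are the vertices of a convex polygon $K_S$, and the solution determines a piecewise quadratic function $u_S$ supported on $K_S$. Normalize the solution by \eqref{eq:mass}. Then, as $\eps\to0$, we have $K_S\to K_h$, and $u_S\to u$ in $C^1_{\rm loc}(\C\setminus\{0\})$. Moreover $n^{-1/2}D_{n,h}\to K_h$ as $n\to\infty$.
\end{thm}

In particular $K_h$ is convex. Pictures of the sandpile suggest that $s_\infty$ is always constant on a family of patches. Our last result shows that this holds only for the two backgrounds of Theorem \ref{thm:patches}, and so fails for the classical sandpile.

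\begin{thm}\label{thm:fans}
Let $h\le0$. There is a set $X\subset K_h$ of positive area such that $X\cap\{s_\infty=c\}$ has zero area for every $c\in\R$.
\end{thm}

Several ideas in the proofs come from earlier work. Ostojic \cite{Ost} observed that the map $z\mapsto z^{-2}$ arranges the patches along a square lattice. Dhar, Sadhu and Chandra \cite{DSC} studied a sandpile on a directed lattice, read the adjacency of its patches from simulations, and deduced their positions from a discrete holomorphic function on a two-sheeted grid. The first of our three substitution rules, and the use of tangent discs to build piecewise quadratic approximations, are due to Levine, Pegden and Smart \cite{LPS16}. The second rule may have a counterpart in the unpublished work \cite{Spo}. Integrals of discrete exponentials are used as in \cite{Ken}.

\subsection{Outline}
Section \ref{sec:pde} recalls the equation for $u$ and gives a criterion for convergence to $u$. Section \ref{sec:nets} contains the linearization. Its main point is that every solution of a system such as \eqref{eq:system} is automatically a tiling of a convex polygon. Section \ref{sec:rules} solves the system inside the gaps between the large discs, which is where \eqref{eq:cubic} arises. Section \ref{sec:exact} solves it on the lattice of large discs and proves Theorems \ref{thm:shape} and \ref{thm:patches}. Section \ref{sec:lower} proves Theorems \ref{thm:linear} and \ref{thm:fans}.

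\section{The Sandpile Equation}\label{sec:pde}

In this section we collect the facts about the scaling limit that we need. Let $\Phi(z)=-\frac1{2\pi}\log|z|$, and define a function $F$ on symmetric matrices by
\[
F\big(M(w,R+r)\big)=r-\dist(w,\Lambda).
\]
It is Lipschitz and nondecreasing in the matrix order, and $F(0)\le0$.

\begin{thm}[\cite{FLP,PS,Bou,LPS17}]\label{thm:known}
Let $h\le2$. The sets $n^{-1/2}D_{n,h}$ are uniformly bounded. The rescaled odometers converge locally uniformly on $\C\setminus\{0\}$ to a continuous function $u$ such that:
\begin{enumerate}
\item[(a)] $u\ge0$, the support of $u$ is bounded, and $u-\Phi$ is bounded near $0$;
\item[(b)] $F(D^2u)\le0$ in $\C\setminus\{0\}$ and $F(D^2u)\ge0$ in $\{u>0\}$, in the viscosity sense.
\end{enumerate}
\end{thm}

For $h=0$ this is stated in \cite[Theorems 1.1 and 1.2]{LPS16}. There the set $\{F\le 0\}$ is described as the closed order ideal generated by the matrices $M(w_C,1+r_C)$, and the packing is drawn at twice our scale. The two descriptions agree because $\sup_C(r_C-|w-w_C|)=\dist(w,\Lambda)$. For other $h$, boundedness is proved in \cite{FLP} and convergence in \cite[Theorem 9.2]{Bou}. Adding the integer-valued polynomial $\frac h2x_1(x_1+1)$ to the odometer turns the constraint $\Delta u_n\le 3-h$ into the one for $h=0$. It shifts Hessians by $M(\frac h2,\frac h2)$, which gives the stated $F$.

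\begin{lem}\label{lem:criterion}
Let $\eps_j\to0$. Let $v_j\ge0$ belong to $C^{1,1}_{\rm loc}(\C\setminus\{0\})$ and vanish outside uniformly bounded compact sets $K^j$. Suppose that
\begin{enumerate}
\item $\Delta v_j=f_j-\sigma_j$ on $\C$, where the $f_j$ are uniformly bounded and $\sigma_j$ is a probability measure on $\{|z|\le\eps_j\}$;
\item $|F(D^2v_j)|\le\eps_j$ almost everywhere in $K^j\cap\{|z|>\eps_j\}$.
\end{enumerate}
Then $v_j\to u$ in $C^1_{\rm loc}(\C\setminus\{0\})$.
\end{lem}

\begin{proof}
We have $v_j=\Phi*(\sigma_j-f_j)$. So the sequence is precompact in $C^1_{\rm loc}(\C\setminus\{0\})$, and each limit $v$ has property (a). For $C^{1,1}$ functions, differential inequalities that hold almost everywhere also hold in the viscosity sense, by Bony's maximum principle \cite{Bony}. Viscosity inequalities pass to locally uniform limits, so $v$ has property (b).

For $t<1$ put $v^t(z)=t^2v(z/t)$. The open set $\{v^t>u\}$ is bounded and stays away from $0$, and on it $F(D^2v^t)\ge0\ge F(D^2u)$. By the comparison principle \cite[Section 2.3]{LPS16}, $v^t-u$ attains its supremum over this set on the boundary, so the set is empty. Letting $t\to1$ gives $v\le u$. Exchanging the roles of $u$ and $v$ gives $v=u$.
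\end{proof}

\begin{lem}\label{lem:hausdorff}
If $h\le1$, or if $h=2$ and $K_2$ is a square with sides parallel to the axes, then $n^{-1/2}D_{n,h}\to K_h$ in the Hausdorff distance.
\end{lem}

\begin{proof}
Every point with $u>0$ is a limit of rescaled toppled sites. For the converse we use the least action principle \cite{FLP}: $u_n$ is the least function $\Z^2\to\Z_{\ge0}$ with $n\delta_0+\Delta u_n\le3-h$.

Fix $\delta>0$ and let $x$ be a site at distance at least $4\delta\sqrt n$ from $\sqrt nK_h$. Put $b_k(y)=\frac12(y_k-x_k)(y_k-x_k+1)$ for $k=1,2$. If $h\le1$, then $b_1+b_2$ has Laplacian $2\le3-h$. For large $n$ it exceeds $u_n=o(n)$ near the boundary of the box of half-side $\delta\sqrt n$ about $x$. Replacing $u_n$ by $\min(u_n,b_1+b_2)$ in the box preserves the constraint, so $u_n(x)=0$. If $h=2$, we may assume that $x$ lies at least $2\delta\sqrt n$ to the right of the square. We then argue in the same way with $b_1$ on the half-plane $y_1\ge x_1-\delta\sqrt n$.
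\end{proof}

\section{Connection Between Nets and the Sandpile Equation}\label{sec:nets}

In this section we show how a solution of a linear system produces a piecewise quadratic function with prescribed Hessians.

A \emph{net} is a connected, locally finite graph embedded with straight edges in the $w$-plane, with all degrees at least two. Its vertices are colored black and white, and each edge joins the two colors. A vertex $v$ has a position $w_v$ and a signed radius $r_v$, which is positive for black vertices and nonpositive for white ones. We think of $v$ as the disc with center $w_v$ and radius $|r_v|$, and require the following.
\begin{enumerate}
\item[(N1)] Adjacent discs are externally tangent: $|w_b-w_v|=r_b-r_v$ if $b$ is black and $v$ is white.
\item[(N2)] The disc $O$ is a white vertex, and every other vertex has $|w_v|\ge R+|r_v|$.
\end{enumerate}
An infinite net is required to have bounded faces. To a finite net we add a black vertex $\infty$, joined by radial rays to at least two white vertices with $|w_v|=N$ and $r_v=0$, where $N>R$. We give it the formal parameters $w_\infty=0$, $r_\infty=-N$. Vertices other than $O$ and $\infty$ are \emph{ordinary}.

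We lift the net to $\Sigma$, so that $O$ and $\infty$ have one lift each and everything else has two. Let $d_e$ be the unit vector pointing along the edge $e$ from its black end to its white end. A \emph{drawing} assigns a point $z_f\in\C$ to each face $f$ of the lifted net in such a way that
\begin{equation}\label{eq:drawing}
z_f-z_{f'}\in\R\sqrt{d_e}\qquad\text{whenever $e$ separates $f$ from $f'$.}
\end{equation}
We call the segment from $z_{f'}$ to $z_f$, or the corresponding vector, the \emph{side} dual to $e$. Going counterclockwise through the faces at a vertex $v$ gives a closed polygon $\pi_v$. Let $W_v$ be its winding number.

Attach to $v$ the matrix $H_v=M(w_v,R+r_v)$. Then $H_O=0$ and $H_\infty=(R-N)I$, while $\det H_v\le0$ for ordinary $v$ by (N2). For an edge $e=bv$ we have
\[
H_b-H_v=(r_b-r_v)M(-d_e,1),
\]
and the kernel of this matrix is $\R\sqrt{d_e}$. So $H_b$ and $H_v$ agree on the side dual to $e$. The increments $H_v(z_f-z_{f'})$ sum to zero around every vertex, and the surface is simply connected. Hence they are the increments of a function $q_f$ on faces, which we take to vanish on the faces at $O$. For each vertex $v$ the affine map
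\[
q_v(z)=q_f+H_v(z-z_f)
\]
does not depend on the choice of a face $f$ at $v$.

The next lemma is a polygonal form of the index formula for plane hedgehogs \cite{MM}.

\begin{lem}\label{lem:turning}
Let $z_0,\dots,z_k=z_0$ be a closed polygon with winding number $W$ and with $z_j-z_{j-1}\in e^{i\phi_j}\R$. Suppose that $0<\phi_{j+1}-\phi_j<\pi$ for $1\le j\le k$, where $\phi_{k+1}=\phi_1+m\pi$.
\begin{enumerate}
\item If $m=1$, then $W\le0$. The polygon is either a point or is contained in the closure of $\{W\neq0\}$.
\item If $m=2$, then $W\le1$. If in addition $W\ge0$ and $W\not\equiv0$, then $\{W=1\}$ consists of the points strictly to the left of all the oriented lines $z_j+e^{i\phi_j}\R$, or of those strictly to the right of all of them. The polygon is the boundary of this convex set.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ lie on none of these lines. Follow the point $e^{-i\phi}(z-x)$, where alternately $z$ moves along the $j$-th side with $\phi=\phi_j$, and $\phi$ increases to $\phi_{j+1}$ with $z=z_j$. Its argument changes in total by $2\pi W(x)-m\pi$. In steps of the first kind its imaginary part is a nonzero constant. In steps of the second kind it rotates clockwise by less than $\pi$. So it crosses the real axis only clockwise, and
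\[
2W(x)=m-\#\{\text{sign changes of }\Im(e^{-i\phi_j}(z_{j-1}-x)),\ 1\le j\le k+1\}.
\]
This gives both inequalities. For $m=1$ the lines are distinct, so $W$ jumps across each side of positive length. This proves (1).

For $m=2$ we have $W(x)=1$ exactly when all the signs agree. They cannot be all positive at $x$ and all negative at $x'$, because $\Im(e^{-i\phi_j}(x-x'))$ cannot be positive for every $j$. This describes $\{W=1\}$. If this set is nonempty, it lies strictly between any two of the lines that are parallel. So the lines are again distinct, and $W$ jumps across each side of positive length.
\end{proof}

\begin{prop}\label{prop:tiling}
Take a nonconstant drawing of a net $G$. If $G$ is infinite, assume that $z_f\to0$ as $f\to\infty$. Then:
\begin{enumerate}
\item $\pi_O$ bounds a convex polygon $K_G$ with nonempty interior. The \emph{patches} $P_v=\{W_v=-1\}$, $v\ne O$, are disjoint and fill $K_G$ up to a null set.
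\item There is a function $u_G$ vanishing outside $K_G$ with $\nabla u_G=q_v$ on $P_v$. It belongs to $C^{1,1}(\C)$ if $G$ is finite, and to $C^{1,1}_{\rm loc}(\C\setminus\{0\})$ otherwise.
\item If $G$ is finite, or if $u_G\to+\infty$ at $0$, then $u_G\ge0$.
\item If $G$ is finite, then $P_\infty$ is convex, and $q_v(P_v)\subset q_\infty(\overline{P_\infty})$ whenever $\det H_v<0$.
\end{enumerate}
\end{prop}

\begin{proof}
Each side belongs to two polygons, with opposite orientations. Hence
\begin{equation}\label{eq:sum}
\sum_vW_v=0\quad\text{almost everywhere.}
\end{equation}
Indeed, the sum is locally finite on $\C\setminus\{0\}$, has zero gradient there, and vanishes far away. Around an ordinary vertex $d_e$ turns by $2\pi$, and around $O$ it turns by $4\pi$. By Lemma \ref{lem:turning}, $W_v\le0$ for ordinary $v$, and $W_O\le1$.

Suppose $G$ is finite. The identity \eqref{eq:sum} also holds for the polygons $q_v(\pi_v)$. For $v=O$ this polygon is a point. For ordinary $v$ its winding number is nonnegative, since $\det H_v\le0$. So $q_\infty(\pi_\infty)$ has nonpositive winding number, and the inclusion in (4) holds. As $q_\infty$ is a homothety, $W_\infty\le0$. Lemma \ref{lem:turning}(2), applied to the reversal of $\pi_\infty$, shows that $P_\infty$ is convex.

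In both cases \eqref{eq:sum} now reads $\sum_{v\neq O}|W_v|=W_O\le1$. If $W_O\equiv0$, then every ordinary polygon is a point and the drawing is constant. So Lemma \ref{lem:turning}(2) gives (1).

Put $q=-\sum_vW_vq_v$. The maps $q_b$ and $q_v$ agree on the side dual to $bv$, so the singular terms in the distributional derivative of $q$ cancel. Thus $Dq=-\sum_vW_vH_v$, which is symmetric and locally bounded (away from $0$ if $G$ is infinite). Since $q$ vanishes outside $K_G$, it is the gradient of a function $u_G$ as in (2).

If $u_G$ in (3) took a negative value, then for small $\eta>0$ the minimum of $u_G-\eta|z|^2$ over a large disc would be attained in the interior. By Bony's principle $D^2u_G$ would be positive definite on a set of positive measure. But no $H_v$ is positive definite.
\end{proof}

On $P_v$ we have $F(D^2u_G)=r_v-\dist(w_v,\Lambda)$. This vanishes when $v$ is a black disc of $\mathcal B$, and it is small when $v$ is a small disc close to $\Lambda$. So drawings of suitable nets give approximate solutions of the sandpile equation.

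\section{The Substitution Rules}\label{sec:rules}

In this section we solve \eqref{eq:drawing} inside the gap between four large discs. All discs considered here have disjoint interiors.

\subsection{M\"obius Invariance}
Let $g(w)=(aw+b)/(cw+d)$, with $ad-bc=1$, have no pole on the region considered. For a side $z$ of $\pi_v$ put
\begin{equation}\label{eq:mobius}
g_*z=\bar d\,z+\bar c\,\overline{M(w_v,r_v)z}.
\end{equation}

\begin{lem}\label{lem:mobius}
If $z$ is dual to the edge $e$, then $g_*z$ is the same for both ends of $e$, and it has the direction prescribed by \eqref{eq:drawing} for the images of these two discs. The map $g_*$ preserves real linear relations among the sides of one polygon. It also preserves the ratio of $|z|^2$ to the sum of the curvatures of the two discs.
\end{lem}

\begin{proof}
The two discs touch at $\omega=w_v+r_vd_e$, where $v$ is either end of $e$. Since $z=d_e\bar z$, we have $M(w_v,r_v)z=\omega\bar z$, and so $g_*z=\overline{(c\omega+d)}\,z$. The map $g$ rotates $d_e$ by the argument of $g'(\omega)=(c\omega+d)^{-2}$, and it divides the sum of the curvatures by $|g'(\omega)|$. Finally, \eqref{eq:mobius} is real linear in $z$.
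\end{proof}

The vectors whose squared length is the sum of the curvatures are the tangency spinors of \cite{Koc}. The reflections $w\mapsto\bar w$ and $w\mapsto-\bar w$ also act on drawings, by $z\mapsto\bar z$ and $z\mapsto i\bar z$.

\subsection{Three Types of Cells}
For the rest of this section translate $\mathcal B$ so that the imaginary axis is one of its lines. Let $C_1,C_2,C_3,C_4$ be the large discs centered at $\frac12$, $\frac12+i$, $-\frac12+i$, $-\frac12$. The packing also contains the discs $C_5,C_6$ of radius $\frac18$ centered at $\frac18+\frac i2$ and $-\frac18+\frac i2$, and the disc $C_7$ of radius $\frac1{24}$ centered at $\frac7{24}+\frac i2$. For tangent black discs $C_j,C_k$ we write $z_{jk}$ for the value of a drawing at the face containing their point of tangency.

A \emph{cell} is a gap between discs of $\mathcal B$ together with a few auxiliary discs in the gap, called its \emph{filler}. Tangent discs of opposite colors are joined by edges. There are three model cells. Each has a family of \emph{standard} drawings, which we list up to translation.

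\smallskip
\emph{The triangle $T$} is the gap between the black discs $C_1,C_2,C_5$. Its filler is the inscribed disc, colored white. All its drawings are standard. They are the real multiples of
\begin{equation}\label{eq:T}
(z_{15},z_{12},z_{25})=(0,\ 2+3i,\ 4).
\end{equation}

\emph{The square $Q$} is the gap between the black discs $C_1,\dots,C_4$. Let $\phi=\arctan(\lambda-1)$. The filler consists of the white disc centered at $\frac i2\tan2\phi$ and tangent to $C_1,C_4$, its three images under quarter turns about $\frac i2$, and the black disc centered at $\frac i2$ and tangent to these four. The last disc has radius $1-\frac{\lambda}{2(2-\lambda)}>0$. The standard drawings $Q(\alpha,\beta)$, $\alpha,\beta\in\R$, have
\begin{equation}\label{eq:Q}
\begin{aligned}
z_{14}&=0,& z_{12}&=\alpha(\lambda-1+i)+\beta(1+(\lambda+1)i),\\
z_{23}&=2i\alpha+2\beta,& z_{34}&=\alpha(\lambda+1+i)+\beta(1+(\lambda-1)i).
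\end{aligned}
\end{equation}
We check that these values extend to the four inner faces. The edges from the lowest white disc to $C_1$, to $C_4$ and to the central disc prescribe the directions $\lambda-1+i$, $1+(\lambda-1)i$ and $1-i$. A quarter turn multiplies directions by $1+i$. For $Q(1,0)$, give the inner faces next to $C_1,C_2,C_3,C_4$ the values
\[
\lambda-1+i,\qquad\lambda-1+i,\qquad1+(3-\lambda)i,\qquad1+(\lambda-1)i.
\]
Then \eqref{eq:drawing} holds, and $Q(0,1)$ is the mirror image of $Q(1,0)$. Four points are of the form \eqref{eq:Q} up to translation if and only if
\begin{equation}\label{eq:Qrule}
z_{23}-z_{14}=-i(z_{12}-z_{34}),\qquad z_{23}+z_{14}-z_{12}-z_{34}=\lambda\,\overline{(z_{12}-z_{34})}.
\end{equation}
These conditions are invariant under the horizontal and vertical reflections of $Q$.

\emph{The corner $Z$} is the same gap with $C_4$ colored white. Its filler is the white disc tangent to $C_1,\dots,C_4$. Let $z_*$ be the value at the face between $C_4$ and the filler. The standard drawings are the real multiples of
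\begin{equation}\label{eq:Z}
(z_*,z_{12},z_{23})=\big(0,\ 1+(1+\sqrt2)i,\ 1+\sqrt2-i\big).
\end{equation}

General cells and their standard drawings are the images of these under M\"obius maps and reflections. We will use
\[
g_0(w)=\frac{w}{1-iw},\qquad g_1(w)=\frac{i}{2+iw},
\]
which send $(C_1,C_2,C_3,C_4)$ to $(C_1,C_5,C_6,C_4)$ and $(C_5,C_2,C_3,C_6)$ respectively. By \eqref{eq:mobius} they act on sides as follows:
\begin{equation}\label{eq:table}
\begin{array}{c|ccc}
&C_1&C_2&C_3\\\hline
g_0&z+i\Re z&2z+i\Re z&2z+\Im z\\
g_1&2z-i\Re z&z-i\Re z&z-\Im z
\end{array}
\end{equation}

\subsection{Refinement}
To \emph{refine} a cell, remove its filler and subdivide it as follows.
\begin{itemize}
\item $T$ becomes the black disc $C_7$ and three triangles.
\item $Q$ becomes the black discs $C_5,C_6$, the squares $g_0Q$ and $g_1Q$, the triangle $T$ and its mirror image.
\item $Z$ becomes the black discs $C_5,C_6$, the corner $g_0Z$, the square $g_1Q$ and the triangle $T$. There is a new edge $C_4C_6$, and the gap between $C_3,C_4,C_6$ stays empty.
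\end{itemize}
In every general cell, the new black discs outside the fillers are inscribed in triangular gaps of the packing, so they belong to $\mathcal B$.

\begin{lem}\label{lem:rules}
Suppose a drawing of a net is standard on a cell. Then the net with this cell refined has a drawing that is standard on each new cell. It agrees with the old drawing outside the cell and at the tangency points of the black discs bounding the cell.
\end{lem}

\begin{proof}
The assertion is a list of linear relations, each among sides belonging to one disc. By Lemma \ref{lem:mobius} it is enough to treat the models.

\emph{The triangle.} Take three times \eqref{eq:T} and put
\[
z_{17}=3+5i,\qquad z_{27}=9+5i,\qquad z_{57}=6-i.
\]
The white disc between $C_1,C_2,C_7$ has center $\frac{17}{48}+\frac i2$ and radius $\frac1{48}$, and it prescribes the directions $3+4i$, $3-4i$, $1$. The one between $C_1,C_5,C_7$ has center $\frac{17+30i}{66}$ and radius $\frac1{66}$, and it prescribes $3+5i$, $6-i$, $1-2i$. The third is the mirror image of the second. So \eqref{eq:drawing} holds.

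\emph{The square.} The drawing $Q(1,-1)$ is the image of $Q(1,1)$ under $w\mapsto\bar w+i$, so by linearity we need only treat $Q(1,1)$. This drawing is invariant under $w\mapsto-\bar w$, so we need only check the right half. Put
\[
t_0=\frac{4-\lambda}{4+\lambda},\qquad t_1=\frac{\lambda(2-\lambda)}{4+\lambda},\qquad t_2=\frac{\lambda^2}{4+\lambda}.
\]
On $g_0Q$ and $g_1Q$ use $t_0$ and $t_1$ times the image of $Q(1,1)$, and on $T$ use $t_2$ times \eqref{eq:T}. The new sides along $C_1$ and $C_2$ must add up to the old ones, and the polygon of $C_5$ must close. By \eqref{eq:table} these conditions are
\begin{align*}
t_0\big(\lambda+(2\lambda+2)i\big)+t_2(2+3i)&=\lambda+(\lambda+2)i,\\
t_2(2-3i)+t_1(2-\lambda-2i)&=2-\lambda-\lambda i,\\
t_0\big(4-2\lambda+(2-3\lambda)i\big)+t_1\big(2\lambda+(\lambda+4)i\big)&=4t_2.
\end{align*}
The first equation and the imaginary part of the second are identities in $\lambda$. Each of the other three real equations is \eqref{eq:cubic}.

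\emph{The corner.} Start from \eqref{eq:Z}, and put
\[
t=\frac{1-\mu}2=\frac{\sqrt2}{\lambda+1+\sqrt2},\qquad\vartheta=(1+2\sqrt2)t-1=\frac{(3-\lambda)t}{\sqrt2}.
\]
Write $z_*'$ for the value at the face between $C_4$ and the filler of $g_0Z$, and set
\begin{equation}\label{eq:cornerrule}
\begin{gathered}
z'_*=i\vartheta,\qquad z_{36}=(1-i)\vartheta,\qquad z_{56}=i\vartheta+\mu(1+2\sqrt2-2i),\\
z_{15}=z_{12}-t(2+3i),\qquad z_{25}=z_{12}+t(2-3i).
\end{gathered}
\end{equation}
On $T$ this is $t$ times \eqref{eq:T}. We have $z_{15}-z_*'=\mu(1+(2+\sqrt2)i)$, so by \eqref{eq:table} the drawing on $g_0Z$ is $\mu$ times the image of \eqref{eq:Z}. Using $\lambda t=\sqrt2-(1+\sqrt2)t$ we find
\begin{align*}
z_{25}-z_{23}&=t\big[1-\lambda-\sqrt2+(\lambda+(\lambda+2)\sqrt2)i\big],\\
z_{56}-z_{23}&=t\big[\lambda-1-3\sqrt2+(3-(\lambda-1)\sqrt2)i\big],\\
z_{36}-z_{23}&=t\big[-2-\lambda-\lambda\sqrt2+(1+(\lambda-1)\sqrt2)i\big].
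\end{align*}
By \eqref{eq:table} this is $t$ times the image of $Q(-1,\sqrt2)$ under $g_1$. Finally, the edges from $C_4$ to $C_1,C_6,C_3$ prescribe the directions $i$, $1-2i$, $1-i$. These are the directions of $z_*'-z_*$, $z_{36}-z'_*$, $z_{36}-z_*$, so \eqref{eq:drawing} holds at those edges too.
\end{proof}

\begin{lem}\label{lem:size}
Start from a standard drawing of $Q$ or $Z$ with sides of length at most $1$, and refine all cells repeatedly. For each cell of generation $j$ there is a closed disc in the $z$-plane containing the drawings of that cell and of all its descendants, such that the squared radii of these discs sum to at most $C(0.95)^j$. In the $w$-plane, the diameters of the cells of generation $j$ tend to zero uniformly.
\end{lem}

\begin{proof}
Let $e_j$ be the sum of the squared lengths of the sides dual to filler edges in generation $j$. We claim that $e_j\le C(0.95)^j$.

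The substitution $w=iy/(1+y)$ conjugates $g_0$ and $g_1$ to $y/(1+y)$ and $y+1$. The matrices of these maps have norm $\varphi=\frac{1+\sqrt5}2$. So a word of length $j$ in $g_0,g_1$ stretches sides by at most $C\varphi^j$. Refining a corner multiplies its squared coefficient by $\mu^2$. Refining a square multiplies the total of the squared coefficients of $Q(1,\pm1)$ by $t_0^2+t_1^2$. We have $\mu^2\varphi^2<0.2$ and $(t_0^2+t_1^2)\varphi^2<0.8$.

For a triangle, let $k$ be the sum of the curvatures of its three bounding discs. By Descartes' theorem the inscribed disc has curvature $k'\le(1+2/\sqrt3)k$. The ratio in Lemma \ref{lem:mobius} has the same value $c$ on all three sides, so the contribution of the triangle to $e_j$ is comparable to $ck$. In the proof of Lemma \ref{lem:rules} we have $c=\frac92$ for the parent and $c=\frac12$ for each child. So refinement multiplies the total of $ck$ by
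\[
\frac{2k+3k'}{9k}\le\frac{5+2\sqrt3}9<0.95.
\]
Squares do not produce corners, and triangles produce only triangles. A change of type costs a bounded factor, so the claim follows.

The drawings of the children of a cell form a connected set that meets the drawing of the cell. So for the radius attached to a cell we can take $C\sum_{l\ge0}\sqrt{e^{(l)}}$, where $e^{(l)}$ is the contribution of its descendants to $e_{j+l}$. Minkowski's inequality gives the stated bound.

Finally, each cell lies inside the circle through its points of tangency. For a square or corner of generation $j$, a diameter of this circle is a Farey interval of length at most $1/(j+1)$. For a triangle bounded by discs of curvatures $k_1,k_2,k_3\ge2$, the circle has curvature $\sqrt{k_1k_2+k_2k_3+k_3k_1}$, and $\max k_l\to\infty$ with the generation.
\end{proof}

\section{The Limit Shape for Background Heights 1 and 2}\label{sec:exact}

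In this section $h\in\{1,2\}$. The large discs are centered at the points $w_{l,m}=l+im+\frac12-R$ with $l,m\in\Z$. We define a net $G_0$ as follows. For $h=2$ all large discs are black, all gaps between them are squares, and the point $O$ is joined to the two large discs that touch there. For $h=1$ the large disc $O$ is white, the other large discs are black, the four gaps next to $O$ are corners, and the remaining gaps are squares. Let $G_j$ be obtained by refining all cells $j$ times.

\subsection{A Contour Integral Representation of the Drawing}
We look for a symmetric function $y_C$ on the lifted black large discs. At the face where $C$ touches $C'$ we put
\begin{equation}\label{eq:zfromy}
\bar z_f=\frac{y_{C'}-y_C}{w_{C'}-w_C}.
\end{equation}
Then the first condition in \eqref{eq:Qrule} holds automatically. With $\partial_1,\partial_2$ the forward differences in $l$ and $m$, the second becomes
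\begin{equation}\label{eq:CR}
2\partial_1y+2i\,\partial_2y+(1+i)\,\partial_1\partial_2y=i\lambda\,\overline{\partial_1\partial_2y}.
\end{equation}
This is a discrete Cauchy--Riemann equation. To solve it, put
\[
a=\frac\lambda2\Big(t+\frac1t\Big),\qquad b=\frac\lambda{2i}\Big(t-\frac1t\Big),\qquad\xi=\frac{a-1}{a+1},\qquad\eta=\frac{b-1}{b+1},
\]
so that $a^2+b^2=\lambda^2$, and let
\[
\Omega=\begin{cases}d\log(a+1)&\text{if }h=2,\\[2pt]
\frac14\,d\log\big((a^2-1)(b^2-1)\big)&\text{if }h=1.\end{cases}
\]
Define
\begin{equation}\label{eq:y}
y_{l,m}=-\frac{\sqrt{2\lambda}}{4\pi}\int_0^{e^{i\pi/4}\infty}t^{1/2}\Big(\xi^l\eta^m\,\Omega-\frac{dt}t\Big).
\end{equation}
For $h=2$ the indices range over $l\ge-1$, $m\ge0$. For $h=1$ they range over $l,m\ge0$, not both zero. The integrand is $O(|t|^{-1/2})$ at $0$ and $O(|t|^{-3/2})$ at infinity.

The points where $a=\pm1$ or $b=\pm1$ lie on the unit circle. Since $1<\lambda<\sqrt2$, none of them is on the contour. The only one with $0\le\arg t\le\frac\pi4$ has $a=1$, and the only one with $\frac\pi4\le\arg t\le\frac\pi2$ has $b=1$.

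\begin{lem}\label{lem:solves}
The numbers $y_{l,m}$ satisfy \eqref{eq:CR} and extend to a symmetric function on $\Sigma$. For $h=1$ they also satisfy $y_{m,l}=e^{i\pi/4}\,\overline{y_{l,m}}$.
\end{lem}

\begin{proof}
Put $\Omega'=-\frac{\sqrt{2\lambda}}{4\pi}(\xi-1)(\eta-1)\xi^l\eta^m\Omega$, so that $\partial_1\partial_2y=\int t^{1/2}\Omega'$. The map $t\mapsto1/\bar t$ reverses the contour and conjugates $a$ and $b$. Hence $\overline{\partial_1\partial_2y}=-\int t^{-1/2}\Omega'$. On the other hand,
\[
\frac2{\eta-1}+\frac{2i}{\xi-1}+1+i=-(b+ia)=-\frac{i\lambda}t .
\]
So the left side of \eqref{eq:CR} is $-i\lambda\int t^{-1/2}\Omega'$, and \eqref{eq:CR} holds.

To extend $y$ by reflection we check its behavior at the two axes. If $w_{l,0}>0$, the integrand has no pole at $a=1$. We can rotate the contour to the positive real axis, so $y_{l,0}$ is real.

For $h=2$ the integrand has no pole at $b=1$, so we can rotate the contour to the positive imaginary axis. There $b$ is real and $\bar a=-a$, so $\xi^{-1}\Omega=d\log(a-1)=\overline\Omega$. This gives $y_{-1,m}=i\,\overline{y_{0,m}}$, as required.

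For $h=1$ we use that $b=\bar a$ on the original contour. There $\Omega$ is real and $\eta=\bar\xi$, which gives $y_{m,l}=e^{i\pi/4}\overline{y_{l,m}}$. In particular $y_{0,m}=e^{i\pi/4}y_{m,0}=i\,\overline{y_{0,m}}$, as required.
\end{proof}

\begin{lem}\label{lem:values}
For $h=2$ we have $y_{0,0}=\frac12\sqrt{\lambda+1}$. For $h=1$ we have $y_{1,0}=2\rho$ and
\[
\delta:=\rho-\Im y_{1,1}=\frac{\sqrt{\lambda+1}}{16}\left(2-\sqrt2+\frac{5\sqrt2-7}{\lambda+1}\right).
\]
\end{lem}

\begin{proof}
For $c>-\lambda$ write $a+c=\frac\lambda{2t}(t+\tau)(t+\tau^{-1})$, where $\tau+\tau^{-1}=2c/\lambda$. Since $\int_0^\infty t^{-1/2}\frac{\tau}{t+\tau}\,dt=\pi\sqrt\tau$, we get
\[
J(c):=-\frac{\sqrt{2\lambda}}{4\pi}\int_0^\infty t^{1/2}\Big(\frac{da}{a+c}-\frac{dt}t\Big)=\frac{\sqrt{2\lambda}}4\big(\tau^{1/2}+\tau^{-1/2}\big)=\frac12\sqrt{\lambda+c}.
\]
For $h=2$ we have $y_{0,0}=J(1)$.

For $h=1$ let $\kappa=\sqrt{\lambda^2-1}$. Then $b^2-1=\kappa^2-a^2$, and expanding $\xi\Omega$ in partial fractions gives
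\[
4y_{1,0}=\Big(2+\frac4{1-\kappa^2}\Big)J(1)+2J'(1)-\frac{1+\kappa}{1-\kappa}J(\kappa)-\frac{1-\kappa}{1+\kappa}J(-\kappa).
\]
We have $\sqrt{2(\lambda\pm\kappa)}=\sqrt{\lambda+1}\pm\sqrt{\lambda-1}$. So the right side equals
\[
\sqrt{\lambda+1}\left(1+\frac1{2(\lambda+1)}+\frac{2\sqrt2+2-2\lambda-\lambda^2}{\sqrt2\,(2-\lambda^2)}\right),
\]
which is $8\rho$ after cancelling the factor $\sqrt2-\lambda$ in the last fraction.

For $y_{1,1}$ use the variable $v=a+b=\sqrt2\,a(e^{-i\pi/4}t)$. From $2(a\pm1)(b\pm1)=(v\pm1)^2-\kappa^2$ we obtain
\[
\xi\eta\,\Omega=\frac1{2\kappa}\sum_\pm\pm\left(\frac{2\pm\kappa}{v+1\pm\kappa}-\frac{1\pm\kappa}{(v+1\pm\kappa)^2}\right)dv .
\]
With $r_\pm=\big(\lambda+(1\pm\kappa)/\sqrt2\big)^{1/2}$ this gives
\[
y_{1,1}=\frac{e^{i\pi/8}}{2\kappa}\sum_\pm\pm\left(\frac{(2\pm\kappa)r_\pm}2+\frac{1\pm\kappa}{4\sqrt2\,r_\pm}\right).
\]
Here $r_+r_-=1+\lambda/\sqrt2$, $r_++r_-=2\cos\frac\pi8\sqrt{\lambda+1}$ and $r_+^2-r_-^2=\sqrt2\kappa$. Therefore
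\[
\Im y_{1,1}=\frac{\sqrt{\lambda+1}}8\left(\sqrt2+\frac{4-5/\sqrt2}{\lambda+1}+\frac{\sqrt2}{\lambda+\sqrt2}\right),
\]
and subtracting this from $\rho$ gives $\delta$.
\end{proof}

\begin{lem}\label{lem:G0}
Formula \eqref{eq:zfromy} extends to a symmetric drawing of $G_0$ that is standard on every cell. For $h=2$ the polygon $\pi_O$ is the square with vertices $\frac12\sqrt{\lambda+1}\,(\pm1\pm i)$. For $h=1$ it is the regular octagon with a vertex at $V=\rho(1+(\sqrt2-1)i)$, and the drawing of the corner in the first quadrant is $V$ minus $\delta$ times \eqref{eq:Z}.
\end{lem}

\begin{proof}
By Lemma \ref{lem:solves} the drawing is standard on every square. For $h=2$, the face above $O$ receives the value $\overline{y_{0,0}-y_{-1,0}}=(1+i)y_{0,0}$. Its images are the vertices of a square whose sides have the prescribed directions $i$ and $1$.

For $h=1$ put $z_*=V$. The images of $V$ are the vertices of an octagon whose sides have the prescribed directions. In the corner we have $z_{12}=i(\overline{y_{1,1}}-2\rho)$, so
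\[
z_{12}-V=i\,\overline{y_{1,1}}-\rho\big(1+(1+\sqrt2)i\big).
\]
Since $y_{1,1}\in e^{i\pi/8}\R$, both terms lie in $e^{3\pi i/8}\R$. The real part is $-\delta$, so $z_{12}-V=-\delta(1+(1+\sqrt2)i)$. By the last part of Lemma \ref{lem:solves}, $z_{23}$ is the reflection of $z_{12}$ in the line $e^{i\pi/8}\R$, which contains $V$. Hence $z_{23}-V=-\delta(1+\sqrt2-i)$.
\end{proof}

\subsection{Asymptotics of the Drawing}
Lemma \ref{lem:rules} now gives a drawing of every $G_j$.

\begin{lem}\label{lem:asymptotics}
If $f$ is a face of $G_j$ at bounded distance from $w\in\Sigma$, then
\[
\bar z_f=(1+o(1))\,(2\pi w)^{-1/2}\qquad\text{as }w\to\infty .
\]
\end{lem}

\begin{proof}
By symmetry we may take $w=w_{l,m}$ as in \eqref{eq:y}. On the contour put $s=\min(|t|,|t|^{-1})$. There $b=\bar a$, and both $\Re a$ and $|a|$ are comparable to $1/s$. Hence
\[
|\xi|=|\eta|\le e^{-cs},\qquad|\xi-1|=|\eta-1|\le Cs,\qquad|\Omega|\le C|dt/t| .
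\]
The part $|t|\le1$ of the contour contributes $O(|w|^{-3/2})$ to $\partial_1y$. For large $t$ we have $\xi=1-\frac4{\lambda t}+O(t^{-2})$, $\eta=1-\frac{4i}{\lambda t}+O(t^{-2})$ and $\Omega=(1+O(t^{-1}))\frac{dt}t$. Rescaling $t$ by $|w|$ and using dominated convergence gives
\[
\partial_1y\sim\frac{\sqrt{2\lambda}}{4\pi}\cdot\frac4\lambda\int_0^{e^{i\pi/4}\infty}t^{-3/2}e^{-4w/(\lambda t)}\,dt=\frac1{\sqrt{2\pi w}},
\]
uniformly in $\arg w$. The same holds for $-i\partial_2y$. This proves the lemma for the faces in \eqref{eq:zfromy}. In particular, the sides in a cell of $G_0$ near $w$ have length $o(|w|^{-1/2})$. Lemma \ref{lem:size} then gives the result for all faces.
\end{proof}

\subsection{Proofs of the First Two Theorems}

\begin{proof}[Proof of Theorem \ref{thm:patches}]
By Lemma \ref{lem:asymptotics}, Proposition \ref{prop:tiling} applies to $G_j$. It gives a function $v_j$ supported on a convex polygon $K^j$. Refinement keeps the lines containing the old sides of $\pi_O$, so the polygons $K^j$ decrease.

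We first identify the singularity of $v_j$. Take a cycle of faces going once around $\Sigma$ near $|w|=L$, with $L$ large. By Lemma \ref{lem:asymptotics} its drawing winds once around a small disc centered at $0$. This winding number is the sum of $W_v$ over the vertices inside the cycle. So the small disc lies in $K^j$ and meets no patch of a vertex inside the cycle. Thus points near $0$ are covered only by patches with $|w_v|$ large, and on these $w_v\sim1/(2\pi\bar z^2)$. Since $D^2\Phi=M(1/(2\pi\bar z^2),0)$, we get
\[
D^2v_j=D^2\Phi+o(|z|^{-2}),\qquad\text{and so}\qquad v_j=\Phi+o(\Phi)\quad\text{as }z\to0 .
\]
Away from $0$ the function $f_j=\Delta v_j$ is bounded by $2R+1$. The harmonic function $v_j-\Phi+\Phi*f_j$ therefore has a removable singularity, so $\Delta v_j=f_j-\delta_0$. Also $v_j\ge0$ by Proposition \ref{prop:tiling}(3).

On the patch of a disc of $\mathcal B$ we have $F(D^2v_j)=0$. On the patch of a filler disc, $|F(D^2v_j)|$ is at most twice the diameter of its cell, which tends to zero by Lemma \ref{lem:size}. Lemma \ref{lem:criterion} gives $v_j\to u$.

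Let $E_j$ be the union of the closed discs that Lemma \ref{lem:size} attaches to the cells of $G_j$. Outside any neighborhood of $0$ this is a finite union, with area $O(0.95^j)$. The filler patches of $G_j$ lie in $E_j$. All later refinements change the polygons only by loops contained in these discs, so they do not change winding numbers outside $E_j$. Define $P_C$ as the set of points having a neighborhood that lies in the patch of $C$ in $G_j$ for all large $j$. It follows that the sets $P_C$ fill $\bigcap_jK^j$ up to a null set.

On $P_C$ we have $D^2u=H_C$, so $\Delta u=2R+2r_C>0$ and $s_\infty=2+2r_C$. As $u$ vanishes outside $\bigcap_jK^j$, we conclude that
\begin{equation}\label{eq:intersection}
K_h=\bigcap_jK^j .
\end{equation}
Finally, by \eqref{eq:zfromy} the maps $H_Cz-y_C$ of two tangent large discs agree at their common face. For the disc touching $O$ on the positive real axis, this map vanishes on the corresponding side of $\pi_O$ by Lemmas \ref{lem:values} and \ref{lem:G0}. Hence $q_C(z)=H_Cz-y_C$ for every black large disc, in every $G_j$.
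\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
For $h=2$ refinement does not change $\pi_O$. So (1) follows from Lemma \ref{lem:G0} and \eqref{eq:intersection}.

For $h=1$ let $V_k$ be the value of $z_*$ in the corner of $G_{k-1}$ in the first quadrant, so that $V_1=V$. The drawing of this corner is $-\delta\mu^{k-1}$ times the image of \eqref{eq:Z} under $g_0^{k-1}$. By \eqref{eq:mobius}, $g_0$ acts on the sides of the white disc $C_4$ by $z\mapsto z-i\Re z$. It fixes $i$ and sends $1-ki$ to $1-(k+1)i$. So \eqref{eq:cornerrule} gives
\[
V_{k+1}=V_k-i\delta\vartheta\mu^{k-1},
\]
and the $k$-th refinement creates the side $\delta\vartheta\mu^{k-1}(-1+(k+1)i)$ starting at $V_{k+1}$. The next refinement shortens this side by the factor $1-\mu$, and later ones leave it unchanged. Since $\delta\vartheta/(1-\mu)=\delta(3-\lambda)/(2\sqrt2)=\gamma$, we have
\[
V_k=V-i\gamma(1-\mu^{k-1}).
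\]
The line through $V_k$ with normal $(k,1)$ is the $k$-th line in \eqref{eq:K1}. The inequality $x_1\le\rho$ follows from \eqref{eq:K1} as $k\to\infty$. Thus \eqref{eq:intersection} gives (2). In both cases Lemma \ref{lem:hausdorff} gives the convergence of the toppled sets.
\end{proof}

\section{The Limit Shape for Lower Background Heights}\label{sec:lower}

\subsection{The Finite Linear System}
Let $h\le1$, so that $R>0$, and let $S$ be an $\eps$-sample. Each Voronoi region is star-shaped about the center of its site \cite{Sha}. For $|w|\ge N$ all the nearest sites belong to $S''$, and there are at most two of them. So the Voronoi vertices lie in $R<|w|<N$, and the unbounded edges are rays separating consecutive points of $S''$.

Let $G_S$ be the following finite net. Its white vertices are the sites. Its black vertices are $\infty$ and the Voronoi vertices $w$, with radius $r=\dist(w,S\cup O)$. Each Voronoi vertex is joined to its nearest sites, and $\infty$ is joined to $S''$. Every face is a quadrilateral containing one Voronoi edge, and the drawings of $G_S$ are exactly the solutions of \eqref{eq:system}.

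\begin{lem}\label{lem:accurate}
For small $\eps$, every ordinary vertex $v\notin S''$ satisfies $0\le F(H_v)\le2\eps$.
\end{lem}

\begin{proof}
For $v\in S'$ we have $F(H_v)=0$. Let $w$ be a Voronoi vertex with radius $r$, and let $x$ be a nearest point of $\Lambda$. Either $x\in O$, or $x$ is within $\eps$ of $S'$, or $|x|>N-\eps$. In each case $r\le|w-x|+2\eps\le\frac12+2\eps$. So the black disc cannot touch both $O$ and $S''$. It touches at least three sites and at most two points of $S''$, so it touches a point of $S'\subset\Lambda$. Hence $r\ge|w-x|$.
\end{proof}

\begin{lem}\label{lem:dimension}
The symmetric drawings of $G_S$ form a real line.
\end{lem}

\begin{proof}
We count unknowns and equations in the first quadrant. Let $F_0$ and $E_0$ count the faces and edges inside it. Let $F_1$ count the faces crossed by its two bounding half-axes, and $E_1$ the edges lying on them. No edge crosses an axis, since it would be its own mirror image and its ends have different colors. All faces are quadrilaterals, so $4E_0+2E_1=2(4F_0+2F_1)$. For a face crossed by an axis, $z_f$ must lie on a given line. The number of real unknowns is therefore
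\[
2F_0+F_1=E_0+\tfrac12E_1 .
\]

Each edge inside the quadrant gives one equation. For an edge on the positive real axis, symmetry forces the dual side to be imaginary. This is the prescribed direction when the white end is nearer to the origin, and then the edge gives no equation. The same holds on the imaginary axis, where the forced direction is $1-i$. Each half-axis runs from the white vertex $O$ to the black vertex $\infty$ along edges and diagonals of faces, and a diagonal joins vertices of equal color. So on each half-axis the edges giving no equation outnumber the others by one. There are $E_0+\frac12E_1-1$ equations in all, and a nonzero solution exists.

If there were two independent solutions, some nonzero combination would have one of the side lines of $\pi_O$ passing through $0$. A nonzero symmetric drawing is not constant. By Proposition \ref{prop:tiling} and symmetry, $0$ is then an interior point of the polygon bounded by $\pi_O$. By Lemma \ref{lem:turning}(2) it lies on no side line, which is a contradiction.
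\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $K_S$ and $u_S\ge0$ be given by Proposition \ref{prop:tiling} for a nonzero symmetric drawing. On ordinary patches $2R\le\Delta u_S\le2R+1+4\eps$, and on $P_\infty$ we have $\Delta u_S=-2(N-R)$. Since $\int\Delta u_S=0$, the patch $P_\infty$ has positive area. We scale the drawing so that
\begin{equation}\label{eq:mass}
2(N-R)\,|P_\infty|=1 .
\end{equation}
Then $|K_S|\le\frac1{2R}+|P_\infty|$. A convex set that is invariant under quarter turns and contains a point $z$ has area at least $2|z|^2$. So the polygons $K_S$ are uniformly bounded, and $P_\infty$ lies within $O(\sqrt\eps)$ of the origin.

Let $v\in S''$ have a nonempty patch. The singular values of $H_v$ are $N\pm R$, so $\diam P_v\le\diam P_\infty$ by Proposition \ref{prop:tiling}(4). The closure of $P_v$ contains $\pi_v$, which shares a vertex with $\pi_\infty=\partial P_\infty$. So $P_v$ also lies within $O(\sqrt\eps)$ of the origin. Lemmas \ref{lem:accurate} and \ref{lem:criterion} now give $u_S\to u$.

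If $K'$ is a subsequential limit of $K_S$, then $u=0$ outside $K'$ and $2R\le\Delta u\le2R+1$ in its interior away from $0$. Hence $K'=K_h$. The last assertion is Lemma \ref{lem:hausdorff}.
\end{proof}

\subsection{The Density Is Not Piecewise Constant}
From now on $h\le0$. For a set $J$ of angles, let $m(J)$ be the length of the part of $\partial K_h$ having an outer normal $e^{i\theta/2}$ with $\theta\in J$. Define $m_S$ in the same way for $K_S$. Since $K_S\to K_h$, we have $m_S\to m$ weakly.

\begin{lem}\label{lem:cutdisc}
There is a large disc $C$ whose interior meets $\partial O$ in an arc $\{Re^{i\theta}:\theta\in I\}$ with $m(I)>0$.
\end{lem}

\begin{proof}
We first show that every exterior angle of $K_h$ is at most $\arcsin\frac1{2R+1}$. This bound is due to Shmalo \cite{Shm} for corners that are exact sectors. We have $u=\Phi-\Phi*f$, where $f$ vanishes outside $K_h$ and $2R\le f\le2R+1$ on $K_h$. Differentiating twice at a point $x\notin K_h$ gives
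\[
\int_{K_h}\frac{f(z)\,dA(z)}{(z-x)^2}=\frac1{x^2}.
\]
Let $x$ approach a corner of opening $2\alpha<\pi$ along the exterior bisector, at distance $\eta\to0$. The right side stays bounded. After multiplication by a fixed phase, the real part of the left side is at least $(c-o(1))\log\frac1\eta$, where
\[
c=\int_{-\alpha}^\alpha\min\{2R\cos2\theta,\ (2R+1)\cos2\theta\}\,d\theta .
\]
So $c\le0$. This forces $\alpha>\pi/4$, and then $c=(2R+1)\sin2\alpha-1$. The bound follows.

If $I$ has length $2\psi$ and $m(I)=0$, then $K_h$ has a corner with exterior angle at least $\psi$. So it is enough to find $C$ with $\sin\psi>\frac1{2R+1}$. Put $x=R-\frac12\in\{\frac12,1,\frac32,\dots\}$, and choose the integer $k\ge1$ with $k^2-k<x\le k^2+k$. Let $C$ be centered at $x+ik$, and put $e=k^2-x\in[-k,k-\frac12]$. The law of cosines gives
\[
4R^2\sin^2\psi=1-\frac{e^2}{x^2+x+e},
\]
and the circles do cross when the right side is positive. So the inequality we need is
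\[
0<\frac{(x^2+x+e)(4x+3)}{4(x+1)^2}-e^2=k^2-\Big(e+\frac12\Big)^2+\frac1{4(x+1)}+\frac{e(4x+3)}{4(x+1)^2}.
\]
This is clear for $e\ge0$. For $e<0$ the first two terms sum to at least $\frac34$, and the last has absolute value at most $k/(k^2+1)\le\frac12$.
\end{proof}

Fix such a disc $C$ and let $A=M(w_C,R+\frac12)$. For $\theta\in I$ let $C_\theta$ be the largest disc in $C$ that is externally tangent to $O$ at $Re^{i\theta}$. Write $w_\theta$ for its center and $r_\theta<\frac12$ for its radius. It touches $\partial C$ at a single point $\omega_\theta=w_C+\frac12\tau_\theta^2$, which lies outside $O$. The two tangency points of $C_\theta$ are distinct, so the unit vector $\tau_\theta$ is not parallel to $ie^{i\theta/2}$. We choose its sign so that $\tau_\theta\cdot e^{i\theta/2}<0$. It is analytic in $\theta$. It is not constant, because $\omega_\theta$ tends to the two points of $\partial C\cap\partial O$ at the ends of $I$. With $\nu_\theta=i\tau_\theta$ and $A_\theta=M(w_\theta,R+r_\theta)$ we have
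\begin{equation}\label{eq:Atheta}
A-A_\theta=(1-2r_\theta)\,\nu_\theta\otimes\nu_\theta,\qquad A_\theta(ie^{i\theta/2})=0 .
\end{equation}

\begin{lem}\label{lem:rulings}
Let $J$ be an open interval whose closure lies in $I$. Then $m$ has a bounded density $m'$ on $J$. Let $\zeta(\theta)$ be the point of $\partial K_h$ with outer normal $e^{i\theta/2}$. There is $c>0$ such that, for almost every $\theta\in J$,
\begin{equation}\label{eq:ruling}
\nabla u\big(\zeta(\theta)+t\tau_\theta\big)=tA\tau_\theta\qquad\text{for }0\le t\le c\,m'(\theta).
\end{equation}
\end{lem}

\begin{proof}
Let $b_j$ be the neighbors of $O$ in the lifted net $G_S$, in counterclockwise order, touching $O$ at angles $\theta_j$. After changing the sign of the drawing if necessary, the side of $K_S$ dual to $Ob_j$ has outer normal $e^{i\theta_j/2}$. Let $\ell_j$ be its length and $d_j=\diam\pi_{b_j}$. Let $p_j\in S$ be the fourth vertex of the face containing $b_j,O,b_{j+1}$. Below, $\theta_j\in J$, the constants $L_1,L_2,\dots$ depend only on $C$ and $J$, and $o(1)$ is uniform as $\eps\to0$.

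The interior of $C_\theta$ contains no point of $S$, while any larger disc with the same tangency to $O$ contains a neighborhood of $\omega_\theta\in\Lambda$. Hence $b_j$ is within $o(1)$ of $C_{\theta_j}$. The points of $S$ on its boundary are not interior to $C$, so they are within $o(1)$ of $\omega_{\theta_j}$. They lie on the short arc from $p_{j-1}$ to $p_j$. The directions prescribed by the corresponding edges are close to $\tau_{\theta_j}$, and they span an angle $\alpha_j\le L_1|p_j-p_{j-1}|=o(1)$. The chords $p_j-p_{j-1}$ are nearly tangent to $\partial C$ and are consistently oriented. So for every short open interval $J'\subset J$,
\begin{equation}\label{eq:angles}
\sum_{\theta_j\in J'}\alpha_j\le L_2|J'|+o(1).
\end{equation}

Let $z_0,\dots,z_k$ be the vertices of $\pi_{b_j}$, where $z_kz_0$ is the side on $\partial K_S$. Let $\phi_1<\dots<\phi_k=\phi_1+\alpha_j$ be the directions of the other sides. The quantity $\Im(e^{-i\phi_l}(z_l-z_0))$ vanishes for $l=1$, and it changes by at most $d_j(\phi_{l+1}-\phi_l)$ from $l$ to $l+1$. So $\pi_{b_j}$ lies within $2\alpha_jd_j$ of the line $z_0+e^{i\phi_1}\R$. The side $z_kz_0$ is uniformly transversal to this line, and therefore $\ell_j\le L_3\alpha_jd_j$. Together with \eqref{eq:angles} this gives
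\[
m(J')\le\liminf_{\eps\to0}m_S(J')\le L_4|J'|\,\liminf_{\eps\to0}\max_{\theta_j\in J'}d_j .
\]
The $d_j$ are bounded, so $m$ has a bounded density on $J$. In particular $\zeta(\theta)$ is unique.

Let $\theta$ be a Lebesgue point with $m'(\theta)>0$. Choose $\theta_j\in J'$ with $d_j$ maximal, let $\eps\to0$, and then shrink $J'$ to $\theta$. Along subsequences $\pi_{b_j}$ converges to a connected subset of $K_h\cap(\zeta(\theta)+\R\tau_\theta)$ that contains $\zeta(\theta)$ and has diameter at least $m'(\theta)/L_4$. By Lemma \ref{lem:turning}(1), $\nabla u_S(z)=H_{b_j}(z-z_0)$ on $\pi_{b_j}$. So on the limiting segment, away from the origin, $\nabla u(z)=A_\theta(z-\zeta(\theta))$. Since $A_\theta\tau_\theta=A\tau_\theta$, this proves \eqref{eq:ruling} for small enough $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fans}]
By Lemma \ref{lem:cutdisc} we can choose $J$ with $m(J)>0$. On $J$ the curve $\zeta$ is Lipschitz, with $\zeta'=m'(\theta)\,ie^{i\theta/2}$. Choose a set $E\subset J$ of positive measure on which \eqref{eq:ruling} holds, $m'$ is bounded away from zero, and $\tau'\ne0$. The map $\Psi(\theta,t)=\zeta(\theta)+t\tau_\theta$ is Lipschitz and has Jacobian $|\nu\cdot(\zeta'+t\tau')|$. For small $t_0$ this is positive on $E\times(0,t_0)$. By the area formula, the image $X$ of this set has positive area, and null subsets of $X$ have null preimages in it.

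Since $\Delta u$ is bounded away from the origin, $\nabla u$ is differentiable almost everywhere. So at almost every point of $E\times(0,t_0)$ we can differentiate \eqref{eq:ruling} in $t$, and in $\theta$ along $E$. For the symmetric matrix $B=A-D^2u(\Psi(\theta,t))$ we get
\[
B\tau=0,\qquad B(\zeta'+t\tau')=A\zeta'=(1-2r_\theta)(\nu\cdot\zeta')\,\nu,
\]
where the last step uses \eqref{eq:Atheta}. Thus $B$ is a multiple of $\nu\otimes\nu$. As $h+\operatorname{tr}A=3$, we obtain
\[
s_\infty(\Psi(\theta,t))=3-(1-2r_\theta)\,\frac{\nu\cdot\zeta'}{\nu\cdot\zeta'+t\,\nu\cdot\tau'} .
\]
The numbers $1-2r_\theta$, $\nu\cdot\zeta'$ and $\nu\cdot\tau'$ are nonzero, so the right side is strictly monotone in $t$. By Fubini's theorem its level sets in $E\times(0,t_0)$ are null, and so are their images under $\Psi$.
\end{proof}

\end{document}
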